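\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\title{\bf Generalized bounded variation\\ and the critical smoothing effect\\ for multidimensional scalar conservation laws}
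\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Bourdarias, Gisclon and Junca proved that, on the line, a convex flux of degeneracy $p$ sends bounded data into $BV^{1/p}$. We reach the same critical exponent in every dimension $d$, without convexity, for every smooth flux which is degenerate of finite order, that is $d<p<\infty$. Regularity is measured by the oscillation of the entropy solution on balls of radius $r$. At every positive time this oscillation is $O(r^{1/p})$ in $L^1_{loc}$, and in space-time it is $O(r^{1/p})$ in $L^q_{loc}$ for all $q<p$. In particular $u(t)$ is locally in $B^{1/p}_{1,\infty}$. This is the endpoint of the range conjectured by Lions, Perthame and Tadmor, and it cannot be improved. When $p=d$ we obtain all exponents below $1/p$.
\end{abstract}

\noindent{\bf AMS Classification}: 35L65, 35B65, 35L67.

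\medskip
\noindent{\bf Key words}: generalized bounded variation, degenerate flux, entropy solution, critical regularity, kinetic formulation.

\section{Introduction}

A nonlinear flux regularizes the entropy solution of
\begin{equation}\label{scl}
\partial_t u+\dv_x f(u)=0,\qquad u(0,\cdot)=u_0\in L^\infty(\R^d).
\end{equation}
For a smooth flux the nonlinearity is measured by an integer $p\ge d$, the degeneracy (Definition \ref{defdeg}). Lions, Perthame and Tadmor \cite{LPT} conjectured that $u(t)\in W^{s,1}_{loc}$ for $t>0$ and all $s<1/p$. Exponents above $1/p$ are excluded by \cite{DW,Ju}.

On the line the critical value itself is attained. Bourdarias, Gisclon and Junca \cite{BGJ} showed, by the Lax--Oleinik formula, that $u(t)\in BV^{1/p}_{loc}$ for convex fluxes. This was extended to all strictly convex fluxes, in spaces $BV^\Phi$, by Castelli and Junca \cite{CJ}, and to smooth nonconvex fluxes by Marconi \cite{Ma}.

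In several dimensions, velocity averaging gives $s<1/(2p+1)$ \cite{LPT}, with improvements under further conditions on the flux in \cite{TT,GL}. Jabin \cite{Ja} reached all $s<1/p$ from a measure bound on $\dv_x f'(u)$, which is available for $d=1$. A proof for $s<1/p$ in all dimensions was announced in the preprint \cite{Pre}. We do not use it, and the recent paper \cite{CHJ} still treats the statement as a conjecture. Silvestre \cite{Si} obtained pointwise information, namely continuity outside the jump set. We know of no smoothing estimate at $s=1/p$ for general bounded data when $d\ge2$.

We prove such an estimate for all smooth fluxes with $d<p<\infty$. When $d=1$, these are the fluxes whose second derivative vanishes somewhere, to finite order. In place of $BV^s$ we use spaces $V^{s,q}$ defined by local oscillations. Like $BV^s$, they control the values of a function and not only its averages. The results are as follows:
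\begin{itemize}
\item if $p>d$, then $u(t)\in V^{1/p,1}_{loc}\subset B^{1/p}_{1,\infty,loc}$ for every $t>0$;
\item if $p>d$, the critical estimate also holds in $L^q_{loc}$ in space-time for every $q<p$;
\item for every finite $p\ge d$, these estimates hold for all $s<1/p$, and then $q=p$ is allowed.
\end{itemize}
We do not reach $s=1/p$ when $p=d$ or when $q=p$.

Sections \ref{sspaces} and \ref{sstab} present the spaces and their stability under \eqref{scl}. The main theorem is stated in Section \ref{smain}. Section \ref{ssub} proves an anisotropic oscillation estimate with an arbitrarily small loss, by induction on the dimension. Section \ref{scrit} removes the loss by a stopping time argument.

\section{$V^{s,q}$ spaces}\label{sspaces}

\subsection{Definition}

We use the maximum norm, so that balls are cubes. If $B$ is a parallelepiped, $kB$ is its concentric dilate. Bounds on functions hold almost everywhere.

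\begin{definition}
For $w\in L^\infty(\R^d)$, let $\overline w_r(x)$ and $\underline w_r(x)$ be the essential supremum and infimum of $w$ on $\{|y-x|<r\}$, and let $\osc_r w=\overline w_r-\underline w_r$. For $0<s\le1$ and $q\ge1$, we say that $w\in V^{s,q}_{loc}$ if
\[
\sup_{0<r<1}r^{-s}\|\osc_r w\|_{L^q(E)}<\infty\quad\text{for every bounded }E\subset\R^d.
\]
\end{definition}

For $q=1$ these are the functions of generalized bounded variation of Keller \cite{Ke}; see \cite{Sa} for their use in several dimensions.

\subsection{Relations with $BV^s$ and Sobolev spaces}

Recall that, on the line, $TV^sw$ is the supremum of $\sum|w(x_i)-w(x_{i-1})|^{1/s}$ over all subdivisions, and that $w\in BV^s$ when it is finite.

\begin{proposition}\label{pspaces}
Let $0<s'<s\le1$.
\begin{enumerate}
\item If $d=1$, then $\int_\R(\osc_rw)^{1/s}\le 2r\,TV^sw$.
\item $V^{s,q}_{loc}\subset B^s_{q,\infty,loc}\subset W^{s',q}_{loc}$.
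\item If $w\in V^{s,1}_{loc}$, then $\osc_rw(x)=O(r^{s'})$ as $r\to0$ for almost every $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. We have $\sum_{k\in\Z}(\osc_rw(x+2kr))^{1/s}\le TV^sw$. Integrate over $0<x<2r$.

2. If $|y|<r$, then $|w(\cdot+y)-w|\le\osc_rw$.

3. The function $\sum_{k\ge1}2^{ks'}\osc_{2^{-k}}w$ is locally integrable.
\end{proof}

\begin{ex}
Let $d\ge2$. A dense union of balls can have finite measure and finite perimeter. Its indicator function is then in $BV$ but in no $V^{s,1}_{loc}$. Thus Sobolev or Besov regularity of order at most one does not imply $V^{s,1}$ regularity.
\end{ex}

\section{Stability for scalar conservation laws}\label{sstab}

The entropy solution of \eqref{scl} is always taken continuous in time with values in $L^1_{loc}$ \cite{Kr}. The operator $\osc_r$ acts on $x$ only.

\begin{theorem}\label{stab}
Let $f\in C^1$, $r>0$ and $0\le t<T$. For every Lipschitz function $\psi\ge0$ with compact support in $\R^d$,
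\begin{equation}\label{mass}
\int\psi\,\osc_ru(T)\le\int\psi\,\osc_ru(t)+\int_t^T\!\!\int\nabla\psi\cdot\big(f(\overline u_r)-f(\underline u_r)\big).
\end{equation}
In particular $\|\osc_ru(t)\|_{L^1(\R^d)}$ is nonincreasing.
\end{theorem}

\begin{proof}
Let $(y_i)$ be dense in $\{|y|<r\}$, and let $U_n^+$ and $U_n^-$ be the maximum and the minimum of $u(t,x+y_i)$ over $i\le n$. A maximum of entropy subsolutions is an entropy subsolution \cite[Section 2.1]{Si}, and symmetrically for minima. Hence $\pm(\partial_tU_n^\pm+\dv f(U_n^\pm))\le0$. These functions are continuous in time in $L^1_{loc}$, so \eqref{mass} holds with $U_n^+,U_n^-$ in place of $\overline u_r,\underline u_r$. At each time $U_n^+\uparrow\overline u_r$ and $U_n^-\downarrow\underline u_r$ almost everywhere, which gives \eqref{mass}. For the last assertion take $\psi=e^{-\eps|x|}$ by approximation, apply Gronwall's lemma and let $\eps\to0$.
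\end{proof}

\section{Smoothing effect for degenerate fluxes}\label{smain}

\subsection{Degeneracy of the flux}

From now on $f\in C^\infty(\R,\R^d)$ and $a=f'$.

\begin{definition}[degeneracy]\label{defdeg}
Let $p(v)$ be the least $k$ such that $a'(v),\dots,a^{(k)}(v)$ span $\R^d$. The degeneracy of $f$ on $[-M,M]$ is $p=\sup_{|v|\le M}p(v)\ge d$. The flux is called degenerate if $p>d$, that is, if $\det(a',\dots,a^{(d)})$ vanishes somewhere in $[-M,M]$.
\end{definition}

The number $1/p$ is the best exponent in the nonlinearity condition of \cite{LPT}; see \cite{Ju,Si}.

\begin{ex}
If $a(v)=(v^{p_1},\dots,v^{p_d})$ with integers $1\le p_1<\dots<p_d$, then $p=p_d$. All these fluxes are degenerate except the Burgers flux $a(v)=(v,\dots,v^d)$. For instance $\partial_tu+u\,\partial_1u+u^3\partial_2u=0$ has $p=3$.
\end{ex}

\subsection{Smoothing effect}

\begin{theorem}[critical smoothing effect]\label{main}
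Let $f$ have finite degeneracy $p$ on $[-M,M]$, let $|u_0|\le M$, and let $u$ be the entropy solution of \eqref{scl}. Let $t,r>0$ and let $E\subset\R^d$ be a cube of side $t$.
\begin{enumerate}
\item If $p>d$, then
\begin{equation}\label{fixed}
\frac1{|E|}\int_E\osc_ru(t)\,dx\le C\Big(\frac rt\Big)^{1/p},
\end{equation}
and, for $1\le q<p$,
\begin{equation}\label{integrated}
\Big(\frac1{t|E|}\int_t^{2t}\!\!\int_E(\osc_ru)^q\Big)^{1/q}\le C\Big(\frac rt\Big)^{1/p}.
\end{equation}
\item For every $p\ge d$, both estimates hold with any $s<1/p$ in place of $1/p$, for $1\le q\le p$.
\end{enumerate}
The constants depend only on $f$, $M$, $q$ and $s$.
\end{theorem}

\begin{remark}[optimality]
The power $1/p$ is the best possible, by the oscillating solutions of \cite{Ju}. Let $p(v_0)=p$ and let $\xi\neq0$ be orthogonal to $a'(v_0),\dots,a^{(p-1)}(v_0)$. Then $\xi\cdot a'(v)=O(|v-v_0|^{p-1})$. For a fixed small $c>0$ and all small $h$, the data $v_0\pm h\sin^2(ch^{-p}\xi\cdot x)$ give plane waves which are smooth for $t\le2$. They satisfy $\osc_ru\equiv h$ for $r=Ch^p$.
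\end{remark}

\begin{remark}
For $d=1$ the $BV^{1/p}$ estimates of \cite{BGJ,Ma} are stronger than Theorem \ref{main}, and \cite{BGJ} only requires a $C^1$ convex flux. The new content is the case $d\ge2$.
\end{remark}

\subsection{Pointwise regularity and asymptotic behavior}

\begin{corollary}
Assume $d<p<\infty$ and let $t>0$. Then $u(t)\in B^{1/p}_{1,\infty,loc}$, and at almost every point $u(t)$ satisfies a H\"older condition of every order less than $1/p$. If $u_0$ is $P\Z^d$-periodic with mean $\langle u_0\rangle$, then $\|u(t)-\langle u_0\rangle\|_\infty\le C(P/t)^{1/p}$.
\end{corollary}

\begin{proof}
Combine \eqref{fixed} with Proposition \ref{pspaces}. In the periodic case $\osc_Pu(t)$ equals the total oscillation of $u(t)$ at every point, and the mean is conserved.
\end{proof}

\section{An estimate below the critical exponent}\label{ssub}

\subsection{Preliminaries}

Put $z=(t,x)$, $Q=(-1,1)^{1+d}$, $F(v)=(v,f(v))$ and $A=F'=(1,a)$. An entropy solution in an open set is a bounded function $u$ such that $\dv_zG(u)\le0$ whenever $G'=\eta'A$ with $\eta$ convex. By \cite{LPT}, $\chi(z,v)=\mathbf 1_{u(z)>v}$ satisfies
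\[
A(v)\cdot\nabla_z\chi=\partial_vm,\qquad \dv_zG(u)=-\int\eta''(v)\,m(\cdot,dv),
\]
for a unique measure $m\ge0$ with compact support in $v$. Over an open set where $u$ takes values in a closed interval $I$, this measure is carried by $\{v\in I\}$. We write $m(B)$ for $m(B\times\R)$. Taking $\eta=v^2/2$ and cutoffs increasing to $\mathbf 1_Q$ shows that $m(Q)\le C$ for solutions on $Q$. For two solutions, Kruzhkov's inequality \cite{Kr} reads
\[
K(u,w):=-\dv_z\big(\sgn(u-w)(F(u)-F(w))\big)\ge0 .
\]

A set of curves $A=(1,a)$ on a compact interval is a \emph{uniform family} if, for some $k$, it is bounded in $W^{k+1,\infty}$ and $\max_{0\le j\le k}|\xi\cdot A^{(j)}(v)|\ge c|\xi|$ for all $\xi$ and $v$. It then satisfies the nonlinearity condition of \cite{LPT} with uniform constants \cite[Section 2.3]{Si}. We use two known results on solutions with values in that interval and flux in a uniform family.
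\begin{itemize}
\item \emph{Compactness} \cite{LPT}. They form a relatively compact set in $L^1_{loc}$.
\item \emph{De Giorgi estimate} \cite{Si}. For open sets $O'\Subset O$ there are $C,\gamma_0>0$ such that, for every solution on $O$ and every level $v$ in the interval,
\begin{equation}\label{DG}
\|(u-v)_\pm\|_{L^\infty(O')}\le C\|(u-v)_\pm\|_{L^1(O)}^{\gamma_0}.
\end{equation}
\end{itemize}
By \eqref{DG}, if $u_n\to u$ in $L^1(O)$, then
\begin{equation}\label{usc}
\limsup_n\|u_n-v\|_{L^\infty(O')}\le\|u-v\|_{L^\infty(O)}.
\end{equation}

If $m=0$, each set $\{u>v\}$ is locally invariant under translation along $A(v)$. So, if $v_0>\dots>v_d$ and $y=\sum s_kA(v_k)$, then
\begin{equation}\label{path}
u(z)>v_0\ \Longrightarrow\ u(z+y)>v_d
\end{equation}
for almost every $z$ such that the corresponding broken line from $z$ to $z+y$ stays in the domain. Such decompositions of $y$ are also used in \cite{ACCM}.

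\begin{lemma}\label{lrough}
Let $u$ be a solution on $Q$ with flux in a uniform family, and let $H,\rho>0$. Outside a set of $z\in Q$ of measure at most $C_H\rho$, the cube $z+\rho Q$ lies in $Q$ and the oscillation of $u$ on it is at most $H$.
\end{lemma}

\begin{proof}
Every interval of values contains $v_0,\dots,v_d$ such that the $A(v_k)$ form a basis. By \eqref{path}, a solution on $\R^{1+d}$ with $m=0$ is therefore constant.

It follows that there is $N=N(H)$ with the following property. If $z+N\rho Q\subset Q$ and the oscillation on $z+\rho Q$ exceeds $H$, then $m(z+N\rho Q)\ge\rho^d/N$. Otherwise, rescaling to $\rho=1$ and letting $N\to\infty$, we find solutions which converge to a constant and contradict \eqref{usc}. Integrating this lower bound in $z$ and using $m(Q)\le C$ proves the lemma, since the points within $N\rho$ of $\partial Q$ have measure $O(N\rho)$.
\end{proof}

The next lemma uses the computation in Perthame's uniqueness proof \cite{Pe}. It is close in spirit to Brenier's level set formulation \cite{Br}.

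\begin{lemma}[quantiles]\label{lquant}
Let $(u^y)$ be a measurable family of solutions on $Q$, with the same flux and with values in $[-1,1]$, indexed by a probability space. Assume $K(u^y,u^{y'})=0$ for all $y,y'$. Let $\bar\chi$ and $\bar m$ be the averages of their kinetic functions and measures. Then for $0<\theta<1$,
\[
U_\theta(z)=\sup\{v:\bar\chi(z,v)>\theta\}
\]
is an entropy solution. These solutions are ordered, $\theta\mapsto U_\theta(z)$ has the same law as $y\mapsto u^y(z)$, and their kinetic measures satisfy $\int_0^1m_\theta\,d\theta=\bar m$.
\end{lemma}

\begin{proof}
Let $\chi^\eps,m^\eps$ be mollifications of $\bar\chi,\bar m$ in $z$. Then $\chi^\eps$ is nonincreasing in $v$, and $m^\eps$ is Lipschitz in $v$ because $\partial_vm^\eps=A\cdot\nabla\chi^\eps$. For $\Phi\in C^2$,
\begin{equation}\label{renorm}
A\cdot\nabla\Phi(\chi^\eps)=\partial_v\big(\Phi'(\chi^\eps)m^\eps\big)-m^\eps\,\partial_v\Phi'(\chi^\eps).
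\end{equation}
With $\Phi(s)=s(1-s)$ we obtain, in distributions,
\[
2\int m^\eps|\partial_v\chi^\eps|=-\dv\int A\chi^\eps(1-\chi^\eps)\,dv\ \longrightarrow\ -\dv\int A\bar\chi(1-\bar\chi)\,dv .
\]
The limit is half the average of $K(u^y,u^{y'})$, hence zero. The last term of \eqref{renorm} is bounded by $\|\Phi''\|_\infty m^\eps|\partial_v\chi^\eps|$, so it tends to zero locally in mass for every $\Phi$. For $\Phi$ nondecreasing and $\eta$ convex this gives $\dv\int_{-1}^1\eta'A\,\Phi(\bar\chi)\,dv\le0$. Letting $\Phi\to\mathbf 1_{(\theta,1]}$ pointwise yields the entropy inequalities for $U_\theta$. The other assertions follow from $\bar\chi=\int_0^1\mathbf 1_{U_\theta>v}\,d\theta$.
\end{proof}

\subsection{Boxes adapted to the flux}

Let $\Gamma(v)=(1,v,\dots,v^d)$. Let $\cS$ be the set of pairs $(A,u)$ such that $A=(1,a)$, $\|A-\Gamma\|_{W^{d+1,\infty}(-2,2)}\le\delta_d$, and $u$ is an entropy solution on $Q$ with $|u|\le1$. We fix $\delta_d$ so small that $A,A',\dots,A^{(d)}$ are uniformly independent. Then $\cS$ is compact in $C^d\times L^1(Q)$. We usually write $u$ for $(A,u)$. The Burgers solutions, for which $A=\Gamma$, form a closed subset $\cB$.

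For $|v|\le1$ and $0<H\le1$, let $L_{v,H}$ be the matrix with columns $H^kA^{(k)}(v)/k!$, $0\le k\le d$. Taylor's formula gives
\begin{equation}\label{taylor}
A_{v,H}(w):=L_{v,H}^{-1}A(v+Hw)=\Gamma(w)+O(H)
\end{equation}
in $W^{d+1,\infty}$ for bounded $w$, with no remainder if $A=\Gamma$. For $H'\le H$ and $|v'-v|\le5H$ we have
\begin{equation}\label{geom}
\begin{gathered}
cH^dQ\subset L_{v,H}Q\subset C_0Q,\qquad L_{v',H}Q\subset CL_{v,H}Q,\\
L_{v,H'}Q\subset L_{v,H}Q\subset(H/H')^dL_{v,H'}Q .
\end{gathered}
\end{equation}
If $A=\Gamma$, then $L_{v,H}$ is lower triangular, with last column $H^de_d$, where $e_d$ is the direction of $x_d$.

A \emph{$(\tau,H)$-box} with value $v$ is a set $B=z+\tau L_{v,H}Q$. It is \emph{admissible} if $B\subset Q$ and $|u-v|\le H$ on $B$. In that case we rescale as in \cite{Si}:
\[
u_B(\zeta)=H^{-1}\big(u(z+\tau L_{v,H}\zeta)-v\big).
\]
By \eqref{taylor} there is $H_*\in(0,1/2]$ such that $(A_{v,H},u_B)\in\cS$ for $H\le H_*$. The $(\tau',H')$-boxes of $u_B$ correspond to $(\tau\tau',HH')$-boxes of $u$. Also
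\begin{equation}\label{mscale}
\tau H^{-2}m_u(B)=\frac{|B|}{|Q|}\,m_{u_B}(Q)\le C|B| .
\end{equation}

Put $c_0=1/(10C_0)$. At a Lebesgue point $z$, let $\tau_H(z)=\tau^u_H(z)$ be the largest $\tau\le c_0\dist(z,\partial Q)$ such that $z+\tau L_{u(z),H}Q$ is admissible, or $0$ if there is none. For $0<\alpha<1$ set
\[
W_u(H)=\int_Q\tau_H(z)^{-\alpha}\,dz .
\]
Lemma \ref{lrough} gives, uniformly on $\cS$,
\begin{equation}\label{apriori}
|\{\tau_H<\tau\}|\le C_H\tau .
\end{equation}

\begin{definition}
A class $\cC\subset\cS$ is \emph{regular} if $\sup_{u\in\cC}W_u(H)\le C_{\alpha,\eps}H^{-\eps}$ for all $\alpha\in(0,1)$, $\eps>0$ and $H\le1$.
\end{definition}

\begin{ex}\label{exfree}
The class $\cC_0=\{u\in\cB:m=0\}$ is regular. Indeed, apply \eqref{path} with $v_k=u(z)+Hw_k$ and fixed nodes $w_k\in(-1,0)$, and then in the reverse direction with nodes in $(0,1)$. Since $\Gamma(v_k)=L_{u(z),H}\Gamma(w_k)$, this gives $\tau_H(z)\ge c\dist(z,\partial Q)$ with $c$ independent of $H$.
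\end{ex}

The aim of this section is the following result.

\begin{theorem}\label{sub}
In every dimension, the class $\cS$ is regular.
\end{theorem}

\subsection{An iteration principle}

\begin{lemma}[covering]\label{lcover}
Let $u\in\cS$ and $H\le H_*$. For each dyadic $\tau$ there is a family $\cW_\tau$ of admissible $(\tau,H)$-boxes, with overlap at most $C_*=C_*(d)$, such that:
\begin{enumerate}
\item every $z$ with $\tau<\tau_H(z)\le2\tau$ lies in $\frac12B$ for some $B\in\cW_\tau$;
\item $\sum_\tau\tau^{-\alpha}\sum_{B\in\cW_\tau}|B|\le C_\alpha W_u(H/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the boxes $z+\tau L_{u(z),H}Q$ with $\tau<\tau_H(z)\le2\tau$, choose a maximal family for which the boxes $\kappa B$ are disjoint. Two admissible boxes which meet have values within $2H$, hence comparable shapes by \eqref{geom}. This gives the first property for a small $\kappa=\kappa(d)$, and the bounded overlap.

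For $B\in\cW_\tau$, either its center is within $3\tau/c_0$ of $\partial Q$, or the oscillation of $u$ on $3B$ exceeds $H$. In both cases $\tau_{H/2}\le C\tau$ on $B$, by \eqref{geom}. So $\sum_{\cW_\tau}|B|\le C|\{\tau_{H/2}\le C\tau\}|$, and we sum over $\tau$.
\end{proof}

A \emph{$(\tau,H)$-packing} is any family of admissible $(\tau,H)$-boxes with overlap at most $C_*$ and $H\le H_*$. A \emph{defect} for a class $\cC$ is a function $D$ on $\cB$ or on $\cS$, with values in $[0,\infty]$, such that $u_n\to u$ and $D(u_n)\to0$ imply $u\in\cC$. The next proposition is an approximation argument of the kind used for elliptic equations in \cite{CP}.

\begin{proposition}\label{piter}
Let $D$ be a defect for a regular class $\cC$. Let $\alpha<\alpha'\le1$, $\nu\ge0$ and $u\in\cB$. Assume that every $(\tau,H)$-packing $\cW$ satisfies
\begin{equation}\label{pack}
\sum_{B\in\cW}|B|\,D(u_B)\le\Lambda\tau^{\alpha'}H^{-\nu}.
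\end{equation}
Then $W_u(H)\le C(1+\Lambda)H^{-\nu-\eps}$ for every $\eps>0$, with $C$ independent of $u$, $\Lambda$ and $H$.
\end{proposition}

\begin{proof}
\textbf{First step.} We claim that, for $0<\lambda<1/2$ and all $w$ in the domain of $D$,
\begin{equation}\label{onestep}
W_w(\lambda)\le C_1\lambda^{-\eps}+C_\lambda D(w),
\end{equation}
with $C_1$ independent of $\lambda$. Suppose that $w_n\to w\in\cC$ in $\cS$ and almost everywhere. By \eqref{usc} and \eqref{geom}, $\liminf\tau_\lambda^{w_n}\ge2^{-d}\tau^w_{\lambda/2}$ almost everywhere. The functions $(\tau_\lambda^{w_n})^{-\alpha}$ are uniformly integrable by \eqref{apriori}. Hence
\[
\limsup_nW_{w_n}(\lambda)\le2^dW_w(\lambda/2)<C_1\lambda^{-\eps}
\]
for a suitable $C_1$. By compactness, $W_w(\lambda)\le C_1\lambda^{-\eps}$ as soon as $D(w)$ is below a threshold depending on $\lambda$. Above that threshold, \eqref{onestep} follows from \eqref{apriori}.

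\textbf{Second step.} If $z\in B\in\cW_\tau$ corresponds to $\zeta\in Q$, then $\tau^u_{\lambda H}(z)\ge\tau\,\tau_\lambda^{u_B}(\zeta)$. The constraint at the boundary is respected because $\dist(z,\partial Q)\ge\tau$. The boxes of Lemma \ref{lcover} cover almost all of $Q$. With \eqref{onestep} we obtain
\begin{equation}\label{rec}
W_u(\lambda H)\le C_2\lambda^{-\eps}W_u(H/2)+C_\lambda\sum_\tau\tau^{-\alpha}\sum_{B\in\cW_\tau}|B|\,D(u_B),
\end{equation}
with $C_2$ independent of $\lambda$. Fix $\lambda$ so that $C_2\lambda^{-\eps}\le(2\lambda)^{-2\eps}$, and put $H_j=(2\lambda)^jH_*/2$. By \eqref{pack},
\[
W_u(H_{j+1})\le(2\lambda)^{-2\eps}W_u(H_j)+C\Lambda H_j^{-\nu}.
\]
Thus $W_u(H_j)\le C(1+\Lambda)H_j^{-\nu-3\eps}$. The other values of $H$ follow from $\tau_H\ge(H'/H)^d\tau_{H'}$ for $H'\le H$.
\end{proof}

\begin{remark}[localization]\label{rloc}
Consider a class which is stable under the zooms $u\mapsto u(z+\ell\,\cdot)$, where $z+\ell Q\subset Q$. To get the conclusion uniformly on this class, it suffices to check \eqref{pack} uniformly for packings contained in $\frac1{16}Q$. Indeed, this bounds $W$ for $u(z+\ell\,\cdot)$ whenever $z+16\ell Q\subset Q$. We can cover $Q$ by such cubes $z+\ell Q$, using $O(\ell^{-d})$ cubes of each dyadic size $\ell$. Their contributions to $W_u$ carry the factor $\ell^{d+1-\alpha}$, and $\sum\ell^{1-\alpha}<\infty$.
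\end{remark}

\subsection{Induction on the dimension}

We first prove that $\cB$ is regular. If $d\ge2$, we assume this in dimension $d-1$.

\begin{lemma}\label{lbv}
For $u\in\cB$, $\alpha<1$ and $\eps>0$, we have $W_u(H)\le C\big(1+|\partial_du|(Q)\big)H^{-\eps}$.
\end{lemma}

\begin{proof}
The solutions independent of $x_d$ form a regular class. For $d=1$ they are constant. For $d\ge2$ they are Burgers solutions in dimension $d-1$, and boxes project onto boxes. The function $D(w)=|\partial_dw|(Q)$ is a defect for this class, and $|B|D(u_B)=|Q|\,\tau H^{d-1}|\partial_du|(B)$. So \eqref{pack} holds with $\alpha'=1$, $\nu=0$ and $\Lambda=C|\partial_du|(Q)$.
\end{proof}

Write $u^y=u(\cdot+ye_d)$. Let $\cN$ be the class of $u\in\cB$ such that $K(u,u^y)=0$ in $Q\cap(Q-ye_d)$ for almost every $y$, hence for every $y$ by continuity. It is stable under zooms.

\begin{lemma}\label{lnc}
The class $\cN$ is regular.
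\end{lemma}

\begin{proof}
We use the defect $D(w)=m_w(Q)$ for $\cC_0$. By Remark \ref{rloc} and a dilation, we may assume that $u$ is defined on $4Q$ and that $\cW$ is a $(\tau,H)$-packing in $\frac14Q$. It is enough to prove, for all $\alpha<1$ and $\eps>0$,
\begin{equation}\label{goal}
\sum_{B\in\cW}|B|D(u_B)\le C\tau^\alpha H^{-\eps}.
\end{equation}
Since $D$ is bounded, we may assume that $\tau$ is small.

\textbf{First step: quantiles.} Apply Lemma \ref{lquant} to the $u^y$, with $y$ uniform in $(-2,2)$. Since $|\partial_d\bar\chi|\le1$, the coarea formula gives $\int_0^1|\partial_dU_\theta|(Q)\,d\theta\le C$. By Lemma \ref{lbv},
\begin{equation}\label{Wtheta}
\int_0^1\big(W_{U_\theta}(H)+W_{U_\theta}(H/2)\big)\,d\theta\le CH^{-\eps}.
\end{equation}

\textbf{Second step: from $u$ to its quantiles.} For $v\in H\Z\cap[-1,1]$ and $k\in\Z^{1+d}$, consider the \emph{cell} $P=\sigma L_{v,H}(k+Q)$ together with the interval $I=[v-2H,v+2H]$. We take $\sigma=C\tau$ so large that each $B\in\cW$ lies in a cell whose $v$ is within $H$ of the value of $B$. Assign $B$ to one such cell. Then $u\in I$ on $B$.

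A \emph{column} consists of the cells with given $v,k_0,\dots,k_{d-1}$. They are translates of each other by multiples of $\ell e_d$, where $\ell=\sigma H^d$. Each is a union of segments of length $2\ell$ in the direction $e_d$, over a common base. Let $G$ be the union of the boxes assigned to a column, and let $P\subset Q$ be any cell of that column. For $z\in G$, the set of $y\in(-2,2)$ with $z-ye_d\in P$ has length $2\ell$. By Lemma \ref{lquant},
\[
\int_0^1|P\cap\{U_\theta\in I\}|\,d\theta\ge\frac\ell2|G|,\qquad
\int_0^1m_\theta(P\times I)\,d\theta\ge\frac\ell2m_u(G).
\]
By \eqref{mscale}, the boxes of the column contribute at most $C\min\{|G|,\tau H^{-2}m_u(G)\}$ to \eqref{goal}. If $G\neq\emptyset$, the column has at least $c/\ell$ cells with $2P\subset Q$. Summing over all such cells,
\begin{equation}\label{cells}
\sum_{B\in\cW}|B|D(u_B)\le C\sum_P\mu(P),
\end{equation}
where
\[
\mu(P)=\min\Big\{\int_0^1|P\cap\{U_\theta\in I\}|\,d\theta,\ \frac\tau{H^2}\int_0^1m_\theta(P\times I)\,d\theta\Big\}.
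\]

\textbf{Third step: estimate of one cell.} Put
\[
E_\theta=\{\tau_H^{U_\theta}\le C'\tau\},\qquad N_\theta(P)=2P\cap\{|U_\theta-v|\le3H\}.
\]
Take $C'$ large. If $z\in N_\theta(P)\setminus E_\theta$ is a Lebesgue point, then \eqref{geom} shows that $|U_\theta-U_\theta(z)|\le H$ on $2P$. It also shows that $2P$ lies in one of the $(\tau',H)$-boxes given by Lemma \ref{lcover} for $U_\theta$, with $\tau'\ge\tau$. Let $O_\theta$ be the union of the cells with $|N_\theta(P)\setminus E_\theta|>0$. Chebyshev's inequality, \eqref{mscale} and Lemma \ref{lcover} give
\begin{equation}\label{EO}
|E_\theta|\le C\tau^\alpha W_{U_\theta}(H),\qquad \tau H^{-2}m_\theta(O_\theta)\le C\tau^\alpha W_{U_\theta}(H/2).
\end{equation}
We claim that
\begin{equation}\label{onecell}
\mu(P)\le C\int_0^1\Big(|N_\theta(P)\cap E_\theta|+\frac\tau{H^2}\,m_\theta\big((P\cap O_\theta)\times I\big)\Big)d\theta .
\end{equation}
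This is clear if, for every $\theta$, $P\cap\{U_\theta\in I\}\subset E_\theta$ up to a null set. Otherwise there is $\theta_0$ with $|U_{\theta_0}-v|\le3H$ on $2P$, and we bound the second term in $\mu(P)$.

Fix $\theta$. If $P\subset O_\theta$ there is nothing to prove, so assume that $N_\theta(P)\subset E_\theta$ up to a null set. The quantiles are ordered. Hence either $U_\theta\ge v-3H$ on $2P$, or $U_\theta\le v+3H$ on $2P$. The two cases are symmetric, and we treat the first. Choose an entropy with $\mathbf 1_I\le\eta''\le1$ which vanishes, together with its flux, on $[v+3H,\infty)$. Choose a cutoff $\varphi$ equal to $1$ on $P$ and supported in $2P$, with $|A(w)\cdot\nabla\varphi|\le C/\tau$ for $|w-v|\le3H$. This is possible by \eqref{taylor}. Testing the entropy equality against $\varphi$ gives
\[
m_\theta(P\times I)\le CH^2\tau^{-1}|N_\theta(P)|,
\]
and \eqref{onecell} follows.

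The sets $2P\times[v-3H,v+3H]$ have bounded overlap. So \eqref{cells}, \eqref{onecell}, \eqref{EO} and \eqref{Wtheta} give \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
Let $\nu_*$ be the infimum of the $\nu>0$ such that $\sup_\cB W_u(H)\le C_\alpha H^{-\nu}$ for every $\alpha<1$. Proposition \ref{piter}, with the class $\cC_0$ and \eqref{mscale}, gives $\nu_*\le2$. Suppose that $\nu_*>0$.

Take $\nu>\nu_*$, and $\alpha<1$ with $\alpha d+\nu>1$. By \eqref{geom}, for $|y|\le1/8$,
\[
\big|\{|u^y-u|>H\}\cap\tfrac12Q\big|\le|\{\tau_H\le C|y|H^{-d}\}|\le C|y|^\alpha H^{-\alpha d-\nu}.
\]
Integration in $H$ gives $\|u^y-u\|_{L^1(Q/2)}\le C|y|^s$ with $s=\alpha/(\alpha d+\nu)$. Using a cutoff, $K(u,u^y)(\frac14Q)\le C|y|^s$.

The function
\[
D(w)=\int_{-2}^2K(w,w^y)\big(Q\cap(Q-ye_d)\big)\,dy
\]
is a defect for $\cN$, by Fatou's lemma. For a $(\tau,H)$-packing in $\frac1{16}Q$, scaling gives
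\[
\sum_B|B|D(u_B)\le C\frac\tau H\int_{-2}^2K\big(u,u^{y\tau H^d}\big)(\tfrac14Q)\,dy\le C\tau H^{ds-1}.
\]
By Lemma \ref{lnc}, Proposition \ref{piter} and Remark \ref{rloc}, $\nu_*\le1-ds=\nu/(\alpha d+\nu)$. Letting $\nu\to\nu_*$ and $\alpha\to1$, we get $\nu_*\le\nu_*/(d+\nu_*)<\nu_*$. This contradiction shows that $\cB$ is regular and closes the induction.

Finally, $D(A,w)=\|A-\Gamma\|_{W^{d+1,\infty}}$ is a defect for $\cB$ on $\cS$, and $D(u_B)\le CH$ by \eqref{taylor}. The derivation of \eqref{rec} applies on $\cS$. With Lemma \ref{lcover} it gives
\[
W_u(\lambda H)\le(C_2\lambda^{-\eps}+C_\lambda H)\,W_u(H/2).
\]
Take $\lambda$ small, and then $H$ small, so that the factor is at most $(2\lambda)^{-2\eps}$. Iterating from \eqref{apriori} proves the theorem.
\end{proof}

\section{The critical exponent}\label{scrit}

When $p>d$, oscillations of critical size occur only near finitely many values of $u$. Near one such value they all travel at almost the same speed. In the moving frame, \eqref{mass} then prevents them from entering a region where $u$ was earlier away from that value. We combine this fact with a count of such regions at successive scales.

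In this section $X=(-1,1)^d$, and all solutions are continuous in time in $L^1_{loc}$.

\subsection{Local estimates near a degenerate value}

Fix integers $1\le p_1<\dots<p_d$, and put $a^H_k(v)=H^{-p_k}a_k(Hv)$. We call $a$ \emph{normalized of type} $(p_1,\dots,p_d)$ if
\[
\|a^H-(v^{p_1},\dots,v^{p_d})\|_{C^{p_d+1}([-2,2])}\le\delta\qquad\text{for all }0<H\le1,
\]
where $\delta$ is a small constant depending on the type. These fluxes form a uniform family, stable under $a\mapsto a^H$. They satisfy $|a(v)|\le2|v|$ for $|v|\le1$.

This is a local normal form. Given $v_0$, let $p_1<\dots<p_d=p(v_0)$ be the orders $k$ at which the span of $a'(v_0),\dots,a^{(k)}(v_0)$ increases. Move with velocity $a(v_0)$ and use the basis $a^{(p_k)}(v_0)/p_k!$. Then $a_k(v_0+v)=v^{p_k}+O(v^{p_k+1})$. After translating $v_0$ to $0$, the flux $a^H$ is normalized for small $H$.

As in \cite{GL}, we separate the values near the degenerate one from the others.

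\begin{lemma}\label{llocal}
Let $w$ be a solution with normalized flux and $|w|\le1$ on $(-2,0]\times2X$. Let $R\le1/4$, $\omega=\osc_Rw$ and $Q^-=(-1,0)\times\frac32X$. Then
\begin{equation}\label{Lp}
\int_{Q^-}\omega^{p_d}\le C_\alpha R^\alpha\qquad\text{for all }\alpha\in(0,1).
\end{equation}
If $p_d=p>d$, there is $\gamma\in(0,1/2]$ such that
\begin{equation}\label{flux}
\int_{Q^-}\omega\,(|w|+\omega)\le CR^{1/p+\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
For $t>0$, replace $w$ by the entropy solution with data $w(0)\mathbf 1_{2X}$. This gives a solution on $2Q$, bounded by $1$. Complete $a$ with the missing monomials $v^j$, $1\le j\le p_d$, and regard $w(2\,\cdot)$ as independent of the new variables. We obtain an element of $\cS$ in dimension $p_d$.

A $(\tau,H)$-box with value $v$ in that dimension projects onto a translate of
\[
\Big\{\tau\sum_{k=0}^{p_d}c_kH^kA^{(k)}(v)/k!\ :\ |c_k|<1\Big\}\subset\R^{1+d}.
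\]
This set contains $c\tau H^{p_d}Q$. It also contains $c\tau H^d|v|^{p_d}Q$. Indeed, $a_j^{(k)}(v)=|v|^{p_j-k}(a_j^{|v|})^{(k)}(\pm1)$, and the matrix $((v^{p_j})^{(k)})_{1\le j,k\le d}$ is invertible at $\pm1$ by Vandermonde's formula. So the inverse of $(a_j^{(k)}(v))_{1\le j,k\le d}$ is $O(|v|^{-p_d})$.

Theorem \ref{sub} now gives, in $Q^-$ and for $0<H,h\le1$,
\[
|\{\omega>2H\}|\le C(RH^{-p_d})^\alpha H^{-\eps},\qquad
|\{\omega>2H,\ |w|\ge h\}|\le C(RH^{-d}h^{-p_d})^\alpha H^{-\eps}.
\]
Take $\eps<1-\alpha$ and integrate in $H$. This yields \eqref{Lp} and $\int_{Q^-\cap\{|w|\ge h\}}\omega^d\le Ch^{-p_d}R^\alpha$. If $p_d=p>d$, then $p\ge2$, and the left side of \eqref{flux} is at most
\[
C\big(hR^{\alpha/p}+h^{-p}R^{\alpha/d}+R^{2\alpha/p}\big).
\]
Choose $h=R^{(1/d-1/p)/(2p)}$ and $\alpha$ close to $1$.
\end{proof}

\begin{lemma}[holes]\label{lhole}
Given $\rho\in(0,1/4]$ and $\lambda\in(0,1)$, there is a power of two $N\ge16/\rho$ with the following property. Let $w$ be a solution with normalized flux such that $|w|\le1$ on $(-2,0]\times X$ and $\|w(0)\|_{L^\infty((1-\rho)X)}>\lambda$. Cut $X$ into $N^d$ equal cubes. Then one of them, $X'$, and an interval $I'\subset(-1,0)$ of length $1/N$ satisfy
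\[
|w|\ge\lambda/4\quad\text{on }I'\times2X'.
\]
\end{lemma}

\begin{proof}
In the cylinder the speed of propagation is at most $2$. Hence $\|w(t)\|_{L^\infty((1-\rho/2)X)}>\lambda$ for $-\rho/4<t<0$. Apply \eqref{DG} at the levels $\pm\lambda/2$. It shows that $|w|>\lambda/2$ on a subset of $(-\rho/2,-\rho/16)\times(1-\rho/4)X$ of measure at least $c(\rho,\lambda)>0$. By Lemma \ref{lrough}, for large $N$ this subset contains a Lebesgue point $z$ such that the oscillation of $w$ on $z+\frac4NQ$ is at most $\lambda/4$. Choose $I'\times X'$ with $z$ in its closure.
\end{proof}

\subsection{A stopping time argument}

\begin{proposition}\label{pcrit}
Let the flux be normalized with $p_d=p>d$, and let $u$ be a solution with $|u|\le1$ on $4Q$. Then $\|\osc_ru\|_{L^q(Q)}\le C_q\,r^{1/p}$ for $1\le q<p$ and $r\le1$.
\end{proposition}

\begin{proof}
\textbf{First step: parameters.} Choose a dyadic $\rho\le1/4$ so small that $\pi_0=1-(1-2\rho)^d$ satisfies $\pi_0\log(1/\rho)<(1-\pi_0)\log2$. Put $\lambda=\rho/16$, and let $N$ be given by Lemma \ref{lhole}. For a small fixed $\sigma>0$,
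\[
\vartheta:=\max\big\{(1-N^{-d})N^\sigma,\ (1-\pi_0)2^{-\sigma}+\pi_0\rho^{-\sigma}\big\}<1 .
\]
Put $b=\max(N,\lambda^{-p})$, and fix $\gamma'\in(0,1)$ with $b^{(d+2)\gamma'}\lambda^{p\gamma}<1$. There is $\vartheta_1<1$ such that
\begin{equation}\label{choice}
b^{(d+2)\gamma'}\lambda^{p\gamma}4^\beta\le\vartheta_1,\qquad\vartheta^{\gamma'/2}2^\beta\lambda^{\alpha-1}\le\vartheta_1
\end{equation}
whenever $\beta\in(0,1)$ and $1-\alpha>0$ are small enough. The number $\vartheta_1$ does not depend on $\alpha$ and $\beta$, which will be fixed in the last step.

Choose a dyadic $\kappa$ with $3\kappa\sum_{\ell\ge0}2^{-\beta\ell}\le1$. We may assume $r\le\kappa/4$. Put $H_j=\lambda^j$, and let $J$ be the largest integer with $\kappa H_J^p\ge4r$. Thus $H_J\le Cr^{1/p}$. For $0\le j\le J$ and $\ell=J-j$, set
\[
\bar\tau_j=\kappa2^{-\lceil\beta\ell\rceil},\qquad t_j=-3+3\sum_{i<j}\bar\tau_i\in[-3,-2],\qquad R_j=\frac r{\bar\tau_jH_j^p}.
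\]
Then $\bar\tau_{j+1}/\bar\tau_j\in\{1,2\}$ and
\begin{equation}\label{Rj}
R_j\le\min\{1/4,\ 2^{\beta\ell}\lambda^{p\ell}\}.
\end{equation}

A \emph{$(\tau,H)$-rectangle} is a set $P=x_P+\prod_k(-\tau H^{p_k},\tau H^{p_k})\subset\R^d$. To \emph{rescale at} $(t_0,P)$ is to consider
\[
w(t,x)=H^{-1}u\big(t_0+\tau t,\ x_P+(\tau H^{p_k}x_k)_k\big).
\]
This is a solution for the normalized flux $a^H$. At corresponding points, $\osc_ru\le H\osc_Rw$ with $R=r/(\tau H^p)$.

\textbf{Second step: the tree.} Fix $T\in(-1,1)$. A \emph{node} of level $j$ is a $(\tau,H_j)$-rectangle $P$, with $\tau\le\bar\tau_j$ dyadic, such that
\begin{equation}\label{node}
|u|\le H_j\quad\text{on }(t_j,T]\times4P .
\end{equation}
Put $\Delta(P)=\bar\tau_j/\tau\ge1$, and call $P$ \emph{saturated} if $\Delta(P)=1$. We start by cutting $X$ into saturated nodes of level $0$. A node of level $j<J$ is subdivided by one of two rules.

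\begin{enumerate}
\item[(a)] Suppose $\|u(t)\|_{L^\infty((1-\rho)P)}>H_{j+1}$ for some $t\in(t_{j+1},T]$. Cut $P$ into $(\tau/N,H_j)$-rectangles and apply Lemma \ref{lhole} after rescaling at $(t,P)$. One of these rectangles, $P'$, and an interval $I'\subset(t_j+2\bar\tau_j,T)$ of length $\tau/N$ satisfy $|u|\ge H_{j+1}/4$ on $I'\times2P'$. We call $P'$ a \emph{hole} and remove it. The other rectangles are the children of $P$. They have level $j$ and $\Delta=N\Delta(P)$.

\item[(b)] Otherwise, cut $P\setminus(1-2\rho)P$, which has measure $\pi_0|P|$, into $(\rho\tau,H_j)$-rectangles. These are children of level $j$, with $\Delta=\Delta(P)/\rho$. Cut $(1-2\rho)P$ into $(\tau',H_{j+1})$-rectangles $P'$, where $\tau'=\min(4\tau,\bar\tau_{j+1})\ge\tau$. Their sides are dyadic fractions, at most $\rho/4$, of those of $P$. Hence $4P'\subset(1-\rho)P$, and \eqref{node} holds at level $j+1$. These children have $\Delta\le\max\{1,\Delta(P)/2\}$.
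\end{enumerate}
A saturated child always has level $j+1$. By the definition of $\vartheta$, both rules give
\begin{equation}\label{moment}
\sum_{P'\text{ unsaturated child of }P}|P'|\,\Delta(P')^\sigma\le\vartheta\,|P|\,\Delta(P)^\sigma .
\end{equation}

Let $P$ be a saturated node of level $j$. Put $\ell=J-j$ and $n=\lfloor\gamma'\ell\rfloor$. If $n=0$, stop and set $Z(P)=P$. Otherwise subdivide for $n$ generations, stopping at saturated descendants. No level exceeds $J$, since $n\le\ell$. Let $Z(P)$ be the union of the holes so produced and of the unsaturated nodes of generation $n$. By \eqref{moment}, the latter have total measure at most $\vartheta^n|P|$.

The rest of $P$ consists of saturated nodes of higher level, and we repeat the procedure in each. It ends after finitely many steps. The sets $Z(P)$ partition $X$ up to a null set, and the saturated nodes of a given level are disjoint.

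\textbf{Third step: the oscillation on $Z(P)$.} We claim that
\begin{equation}\label{ZP}
\int_{Z(P)}\osc_ru(T)\le C\,H_J\,\vartheta_1^{\,\ell}\,|P| .
\end{equation}
If $n=0$, then $\ell<1/\gamma'$, and this follows from $\osc_ru(T)\le2H_j$ on $P$.

Let $n\ge1$. Rescale at $(T,P)$, keep the same names for the rescaled sets, and put $\omega=\osc_{R_j}w$. We have $|w|\le1$ on $(-S,0]\times4X$, where $3\le S=(T-t_j)/\bar\tau_j\le C2^{\beta\ell}$. Applying \eqref{flux} on at most $S$ time intervals,
\[
\mathcal I:=\int_{-S+1}^0\int_{\frac32X}\omega\,(|w|+\omega)\le CSR_j^{1/p+\gamma}.
\]
Since $|a^{H_j}(v)|\le2|v|$, the difference of fluxes in \eqref{mass} is at most $2\omega(|w|+\omega)$. Hence, for $\psi\ge0$ supported in $\frac32X$ and $-S+1<t<0$,
\begin{equation}\label{static}
\int\psi\,\omega(0)\le\int\psi\,\omega(t)+C\|\nabla\psi\|_\infty\,\mathcal I .
\end{equation}

Every rectangle $P'$ of $Z(P)$ has sides at least $b^{-n}$ and satisfies $2P'\subset\frac54X$. Choose a cutoff $0\le\psi_{P'}\le1$, equal to $1$ on $P'$ and supported in $2P'$, with $|\nabla\psi_{P'}|\le Cb^n$.

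If $P'$ is a hole, its interval $I'$ lies in $(-S+2,0)$ and has length at least $b^{-n}$, and $|w|\ge b^{-n}/4$ on $I'\times2P'$. Averaging \eqref{static} over $t\in I'$ gives $\int_{P'}\omega(0)\le Cb^{2n}\mathcal I$. There are at most $Cb^{dn}$ holes.

For the unsaturated nodes of generation $n$, use $\psi=\max\psi_{P'}$. Its support has measure at most $C\vartheta^n$. Average \eqref{static} over $-1<t<0$, and use the Cauchy--Schwarz inequality and \eqref{Lp}, recalling that $p\ge2$. These nodes contribute at most $C\vartheta^{n/2}R_j^{\alpha/p}+Cb^n\mathcal I$.

Altogether, by \eqref{Rj} and \eqref{choice},
\[
\int_{Z(P)}\omega(0)\le C\big(b^{(d+2)n}SR_j^{1/p+\gamma}+\vartheta^{n/2}R_j^{\alpha/p}\big)\le C\lambda^\ell\vartheta_1^{\,\ell}.
\]
Since $H_j\lambda^\ell=H_J$, this is \eqref{ZP}.

\textbf{Fourth step: summation.} Let $P_j$ be the $(\bar\tau_j,H_j)$-rectangle centered at $0$. Let $\Omega_j$ be the set of $(T,x)\in\overline Q$ such that
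\[
|u|\le H_j\quad\text{on }(T-2\bar\tau_j,T]\times(x+2P_j).
\]
It is closed, and $\Omega_0=\overline Q$. The sets $Y_j=\Omega_j\setminus\bigcup_{j<i\le J}\Omega_i$ partition $\overline Q$.

If $x\in Z(P)$ in the construction at time $T$, and $P$ has level $i$, then $(T,x)\in\Omega_i$ by \eqref{node}. So the section of $Y_j$ at time $T$ is covered, up to a null set, by the sets $Z(P)$ of levels $i\le j$. Sum \eqref{ZP} and then integrate in $T$:
\begin{equation}\label{Y1}
\|\osc_ru\|_{L^1(Y_j)}\le CH_J\,\vartheta_1^{\,J-j}.
\end{equation}

Next, tile $\overline Q$ by translates of $[0,\bar\tau_j]\times\frac12\overline{P_j}$. In a tile which meets $\Omega_j$, pick $(T,x)\in\Omega_j$ with the largest $T$. The part of $\Omega_j$ in this tile lies in $[T-\bar\tau_j,T]\times(x+\overline{P_j})$. Rescale at $(T,x+P_j)$, apply \eqref{Lp}, and sum over the tiles:
\begin{equation}\label{Yp}
\|\osc_ru\|_{L^p(Y_j)}\le CH_jR_j^{\alpha/p}\le CH_J\,(2^\beta\lambda^{\alpha-1})^{J-j}.
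\end{equation}

Write $1/q=\theta+(1-\theta)/p$, where $\theta>0$ because $q<p$. Fix $\beta$ and $1-\alpha$ so small that \eqref{choice} holds and $\vartheta_2:=\vartheta_1^{\theta}(2^\beta\lambda^{\alpha-1})^{1-\theta}<1$. H\"older's inequality, \eqref{Y1} and \eqref{Yp} give $\|\osc_ru\|_{L^q(Y_j)}\le CH_J\vartheta_2^{\,J-j}$. The sum over $j$ is at most $CH_J\le Cr^{1/p}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For the first part put $\mu=q/p$. For the second it suffices to take $q=p$, and we put $\mu=sp$. In both cases $\mu<1$. By translation, dilation and a finite covering, the space-time estimates follow from
\begin{equation}\label{last}
\int_Q(\osc_ru)^q\le Cr^\mu,\qquad 0<r\le1,
\end{equation}
for solutions on $3Q$ with $|u|\le M$. Larger radii are handled by $\osc_ru\le2M$.

Cover $[-M,M]$ by finitely many open intervals on each of which the flux has a normal form. If the type has $p_d<p$, then \eqref{Lp} gives $\int\omega^q\le CR^{\alpha\min(1,q/p_d)}\le CR^\mu$ for $\alpha$ close to $1$. If $p_d=p$, the same bound is given by Proposition \ref{pcrit} for the first part, and by \eqref{Lp} for the second. Hence there are $H_0>0$ and $N_0\ge2$ with the following property. If the oscillation of $u$ on $z+N_0\ell Q\subset3Q$ is at most $H_0$, and $z+\ell Q\subset Q$, then
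\begin{equation}\label{whit}
\int_{z+\ell Q}(\osc_ru)^q\le C\ell^{d+1}(r/\ell)^\mu .
\end{equation}
For $r\ge c\ell$ this inequality is trivial.

Consider the maximal dyadic subcubes $z+\ell Q$ of $Q$ which satisfy this oscillation condition. By Lemma \ref{lrough} they cover almost all of $Q$. Those of size $\ell$ have total measure at most $C\ell$, again by Lemma \ref{lrough}, because the condition fails for their parents. Summing \eqref{whit} gives $Cr^\mu\sum_\ell\ell^{1-\mu}\le Cr^\mu$, which is \eqref{last}.

It remains to treat a fixed time $t$. Take $\psi=1$ on $E$, supported in $2E$, with $0\le\psi\le1$ and $|\nabla\psi|\le C/t$. Average \eqref{mass} over starting times in $(t/2,t)$. Since $|f(\overline u_r)-f(\underline u_r)|\le C\osc_ru$, we get
\[
\int_E\osc_ru(t)\le\frac Ct\int_{t/2}^t\int_{2E}\osc_ru .
\]
The space-time estimate with $q=1$ now gives \eqref{fixed}, and likewise its analogue in the second part. \qed

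\end{document}
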